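\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.05in]{geometry}

\newcommand{\mmp}{\mathbb{P}}
\newcommand{\me}{\mathbb{E}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\mn}{\mathbb{N}}
\newcommand{\mz}{\mathbb{Z}}
\newcommand{\vf}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\law}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\be}{\mathbf{e}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assertion}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Absolute continuity for critical and nearly critical\\ matrix perpetuities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $(A_1,B_1),(A_2,B_2),\ldots$ be i.i.d.\ with a compactly
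supported law on ${\rm GL}_d(\mr)\times\mr^d$, $d\geq2$. Assume that the
matrices are strongly irreducible and proximal with top Lyapunov exponent
zero, and that the maps $x\mapsto A_kx+B_k$ have no common fixed point. The
perpetuity $\sum_kA_1\cdots A_{k-1}B_k$ then diverges, and the associated
recursion has an infinite invariant Radon measure. We prove that every
one-dimensional marginal of this measure is absolutely continuous, although
the measure itself may be singular. No density, entropy, separation or
Diophantine condition is imposed, and the law may have just two atoms. We also
show that the marginals of the $n$th partial sum become locally uniform down
to the scale $e^{-cn}$, and that absolute continuity of all one-dimensional
marginals holds for \emph{every} convergent perpetuity in a neighborhood of a
critical one. In particular, the matrix analogues of Bernoulli convolutions
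have densities for all parameters close enough to the radius of convergence.
\end{abstract}

\noindent Key words: absolute continuity; critical case; invariant Radon
measure; perpetuity; products of random matrices

\section{Introduction and results}

Let $(A_k,B_k)_{k\in\mn}$ be independent copies of a pair $(A,B)$ formed by an
invertible $d\times d$ matrix and a vector of $\mr^d$, and let $\mu$ be the law
of this pair. The two components may depend on each other in any way. Put
$g_k(x):=A_kx+B_k$, $g_{m,n}:=g_m\circ\cdots\circ g_n$, $M_0:={\rm Id}$ and
\[
M_n:=A_1\cdots A_n,\qquad Z_n:=g_{1,n}(0)=\sum_{k=1}^nM_{k-1}B_k,\qquad n\in\mn.
\]
Denote by $\lambda_1\geq\ldots\geq\lambda_d$ the Lyapunov exponents of $(M_n)$.
If $\lambda_1<0$, then under mild moment conditions $Z_n$ converges a.s.\ to a
limit $Z$, a {\it perpetuity}. The law of $Z$ is the stationary law of the
recursion $X_n=A_nX_{n-1}+B_n$. In the {\it critical case} $\lambda_1=0$ the
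series diverges, degenerate situations aside \cite{BP}. The stationary law is
then replaced by an infinite Radon measure $\nu$ which is {\it invariant}:
\[
\nu(F)=\int\mmp\{Ax+B\in F\}\,\nu(\dd x)\quad\text{for all Borel }F\subset\mr^d.
\]

Divergent perpetuities have mostly been studied on the logarithmic scale. For
$d=1$ and positive entries, Iksanov, Pilipenko and Samoilenko \cite{IPS} derive
functional limit theorems for $\log Z_n$ by comparing the sum with its largest
term; see also \cite{BI}. Such theorems determine the size of $Z_n$. They say
nothing about the way its law is spread locally, because this depends on all
the smaller terms. For convergent perpetuities the basic local question is
whether the law is absolutely continuous or singular \cite{AIR}, and it is
notoriously hard when $\mu$ is discrete. The simplest example is the Bernoulli
convolution, the law of $\sum_k\pm\rho^k$. It is singular for some
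$\rho\in(1/2,1)$ \cite{Erdos} and absolutely continuous for almost all of them
\cite{Solomyak}. To our knowledge it is still unknown whether it is absolutely
continuous for all $\rho$ close to $1$.

We answer the local question for the one-dimensional marginals of matrix
perpetuities, at and near criticality. Our standing assumption is as follows.

\medskip
\noindent {\bf Condition (H).} {\it $d\geq2$, and $\mu$ has compact support in
${\rm GL}_d(\mr)\times\mr^d$. The semigroup generated by the support of $A$ is
strongly irreducible (it preserves no finite union of proper nonzero subspaces)
and proximal (it contains a matrix with a simple dominant eigenvalue). Further,
$\mmp\{Ax+B=x\}<1$ for every $x\in\mr^d$, and $\lambda_1=0$.}
\medskip

Apart from compactness of the support, this is the usual setting of the
multidimensional critical case. Under (H), Aoun, Brofferio and Peign\'e
\cite{ABP1,ABP2} proved that a nonzero invariant Radon measure exists, is
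infinite, and is unique up to a constant factor. This extends the theorem of
Babillot, Bougerol and \'Elie \cite{BBE}. The behavior of $\nu$ at infinity is
studied in \cite{GMX}.

Throughout, $\theta$ denotes a linear form on $\mr^d$ of norm one, written as a
row vector. The image of a measure $\varrho$ under a map $P$ is denoted by
$P\varrho$, so that the measures $\theta\nu$ are the one-dimensional marginals
of $\nu$. Here is our main result.

\begin{thm}\label{main}
Suppose that {\rm (H)} holds, and let $\nu$ be an invariant Radon measure. Then,
for every $\theta$, the measure $\theta\nu$ is Radon and absolutely continuous.
Moreover, there is $c>0$ such that its density $f_\theta$ satisfies
\[
\sup_\theta\int_{-D}^D|f_\theta(y+h)-f_\theta(y)|\,\dd y\leq
C_D\exp\big(-c\sqrt{\log(1/h)}\big),\qquad h\in(0,1),
\]
for every $D>0$ and some $C_D<\infty$.
\end{thm}

These densities need not come from a joint density. In fact, the theorem does
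not extend even to two-dimensional marginals.

\begin{assertion}\label{sing}
Suppose that {\rm (H)} holds, that $\mu$ is supported by $k$ points and that
$\log k<|\lambda_2|$. Then $\nu$ is carried by a set whose image under every
linear map $\mr^d\to\mr^2$ has zero area. In particular, $\nu$ is singular.
\end{assertion}

For an example, let $A$ take two values in ${\rm SL}_2(\mr)$ which have large
positive entries and no common eigenvector, and multiply it by the constant
that makes $\lambda_1$ vanish.

The next result is a local limit theorem for the divergent perpetuity itself.
We write $d_{\rm TV}$ for the total variation distance between the laws of two
random variables.

\begin{thm}\label{main2}
Suppose that {\rm (H)} holds, and let $U$ be a standard normal variable
independent of $(Z_n)$. There is $c_*>0$ such that, for every $b>0$,
\[
\lim_{n\to\infty}\ \sup_\theta\ d_{\rm TV}\big(\theta Z_n+e^{-c_*n}U,\
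\theta Z_n+bU\big)=0.
\]
In particular, the fractional part of $\theta Z_n+e^{-c_*n}U$ converges in total
variation to the uniform law on $[0,1)$.
\end{thm}

\begin{rem}
The exponential order of the resolution is optimal, since $Z_n$ takes at most
$k^n$ values when $\mu$ has $k$ atoms. The theorem is false for $d=1$. Indeed,
if $B=1$ and $A$ equals $2$ or $1/2$ with equal probabilities, then $Z_n$ belongs
to $2^{-j}\mz$ for some $j$ of order $\sqrt n$.
\end{rem}

Our estimates are stable under perturbations of $\mu$. They therefore reach
into the convergent regime, and leave no exceptional parameters there.

\begin{thm}\label{main3}
Suppose that $\mu$ satisfies {\rm (H)}, and let $\mathcal{C}\subset{\rm
GL}_d(\mr)\times\mr^d$ be a compact set containing its support. Among the
probability measures on $\mathcal{C}$ there is a weak neighborhood of $\mu$ with
the following property. If the law of $(A,B)$ lies in this neighborhood and has
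a negative top Lyapunov exponent, then $\theta Z$ has a density for every
$\theta$.
\end{thm}

\begin{cor}\label{bern}
Let $d\geq2$, and let the law of $A$ be compactly supported in ${\rm
GL}_d(\mr)$, strongly irreducible and proximal, with arbitrary top exponent
$\lambda_1$. Let $v\in\mr^d\setminus\{0\}$. There is $\delta>0$ such that
\[
\sum_{k\geq0}\pm\rho^k\,\theta A_1\cdots A_kv
\]
has a density for all $\theta$ and all
$\rho\in(e^{-\lambda_1}-\delta,e^{-\lambda_1})$. Here the signs are fair, and
independent of each other and of the matrices.
\end{cor}

The closest earlier results that we know of concern the contractive case.
Varj\'u \cite{Varju} and Kittle and Kogler \cite{KK} prove absolute continuity
of self-similar measures under quantitative arithmetic or separation
conditions. For strongly irreducible and proximal self-affine measures,
B\'ar\'any, K\"aenm\"aki and Kolossv\'ary \cite{BKK} find the dimension of every
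projection onto a line under exponential separation. Algom, Rodriguez Hertz and
Wang \cite{ARW} give a quantitative criterion for absolute continuity of all
line projections of a planar self-affine measure. In the critical case there is
no contraction, the measure is infinite, and no information on its dimension is
available beforehand.

The proof has two parts. The first is a projection estimate, Proposition
\ref{proj}, for the random direction $\theta M_N$, whose limit law may have very
small dimension. Theorems on the dimension of projections in directions drawn
from such singular measures are proved in \cite{OS,CSWZ}. We need cancellation
at high frequencies instead, and we obtain it by merging atoms in pairs. The
idea of gaining a constant factor each time two terms have a random relative
phase goes back to Dolgopyat \cite{Dol}. Spread of the mass along the fibers of
a projection is also the source of the entropy gain in \cite{LPZ}. The second
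part is an iteration which replaces any hypothesis on dimension. A long
composition $g_{1,N}$ squeezes space onto a random line while changing lengths
along that line very little, and the line is unlikely to pass near a given
point. Together with the projection estimate, this lowers the height of the
high frequency part of a marginal by a fixed power of the frequency. After a
bounded number of repetitions that part is negligible.

\section{Proof of Theorem \ref{main}}

Fix a law $\mu$ satisfying (H), a compact set $\mathcal{C}$ as in Theorem
\ref{main3}, and $C_0\geq1$ such that $\|A\|$, $\|A^{-1}\|$ and $|B|$ are at most
$e^{C_0}$ on $\mathcal{C}$. A {\it neighborhood} always means a weak neighborhood
of $\mu$ among the probability measures on $\mathcal{C}$. A statement holds in a
neighborhood if it holds, with the same constants, whenever the law of $(A,B)$
belongs to it. The $\lambda_i$ always refer to $\mu$ itself. The letters $c,C$
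denote positive constants which may change from line to line, and $\law(Y)$ is
the law of $Y$.

We use three classical facts, for which we refer to \cite[Part A, Chapters III
and V]{BL} and \cite[Theorem 4.11]{BQ}.
\begin{itemize}
\item[(F1)] For a compactly supported strongly irreducible law,
$n^{-1}\log|A_n\cdots A_1v|$ converges to the top exponent a.s.\ for each unit
vector $v$, and the expectations converge uniformly in $v$. Under (H) this
applies to $A$, $A^{\sf T}$ and $A^{-1}$, whose top exponents are $0$, $0$ and
$-\lambda_d$.
\item[(F2)] Under (H), $\lambda_2<\lambda_1=0$. We put $\gamma:=|\lambda_2|/2$.
\item[(F3)] Under (H), $n^{-1/2}\log\|M_n\|$ converges in distribution to a
centered normal law with positive variance.
\end{itemize}

Fix a real even Schwartz function $\vf$ on $\mr$ whose Fourier transform equals
$1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $a\in\mz$ put
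\[
\vf_a(y):=e^a\vf(e^ay),\qquad \psi_a:=\vf_{a+1}-\vf_a.
\]
The $L^1$-norms of these functions do not depend on $a$, and $\widehat\psi_a$ is
supported in $\{e^a\leq|t|\leq6e^a\}$. All three theorems rest on the following
estimate.

\begin{thm}\label{key}
There exist $K_0\in\mn$ and a neighborhood in which the following holds. Let
$x\in\mr^d$ and $u(x):=\lfloor\log(1+|x|)\rfloor$. If $s,n\in\mn$ satisfy
$K_0s\leq n\leq3K_0s$, then
\[
\sup_\theta\big\|\psi_{s-u(x)}*\law(\theta g_{1,n}(x))\big\|_1\leq Ce^{-c\sqrt s},
\]
where $c$ and $C$ do not depend on $x$, $s$ and $n$.
\end{thm}

The first two lemmas are of a standard kind. We prove them because we need
their uniformity in a neighborhood.

\begin{lemma}\label{ld}
For each $\ve\in(0,\gamma/10)$ there is a neighborhood in which the following
holds for all $n\geq0$, $z\geq0$, $\delta\in(0,1)$, all $\theta$ and all unit
vectors $v$.

\noindent (a) With probability at least $1-Ce^{-c(n+z)}$,
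\[
\|M_n\|\leq e^{\ve n+z},\qquad \min(|M_nv|,|\theta M_n|)\geq e^{-\ve n-z},\qquad
\|{\wedge^2}M_n\|\leq e^{(\lambda_2+\ve)n+z}.
\]
(b) $\mmp\{|\theta M_nv|<e^{-4\ve n}\}\leq Ce^{-cn}$.

\noindent (c) $\mmp\{|\theta M_nv|\leq\delta|\theta M_n|\}\leq C(\delta^c+e^{-cn})$.
\end{lemma}
\begin{proof}
(a) By (F1) and the definition of the exponents, there is $m$ such that, under
$\mu$,
\[
\me\log\|M_m\|<\frac{\ve m}2,\qquad
\me\log\|{\wedge^2}M_m\|<\Big(\lambda_2+\frac\ve2\Big)m,
\]
and both $\inf_v\me\log|M_mv|$ and $\inf_\theta\me\log|\theta M_m|$ exceed
$-\ve m/2$. By compactness, these strict inequalities persist in a neighborhood.
Cut $M_n$ into blocks of length $m$ and apply the Azuma--Hoeffding inequality.
For the two operator norms use submultiplicativity, and for $M_nv$ reveal the
blocks from the right.

(b) Write $M_n=s_1pq^{\sf T}+W$, where $p,q$ are unit vectors, $s_1=\|M_n\|$ and
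$\|W\|=\|{\wedge^2}M_n\|/s_1$. On the event in (a) with $z=0$ we have $\|W\|\leq
e^{-\gamma n}$, and both $s_1|\theta p|$ and $s_1|q^{\sf T}v|$ are at least
$e^{-\ve n}-e^{-\gamma n}$. Hence, for large $n$,
\[
|\theta M_nv|\geq(e^{-\ve n}-e^{-\gamma n})^2e^{-\ve n}-e^{-\gamma n}\geq e^{-4\ve n}.
\]

(c) Put $j:=\min(n,\lfloor(6\ve)^{-1}\log(1/\delta)\rfloor)$. Condition on the
first $n-j$ matrices, and apply (a) and (b) to the last $j$ matrices and the form
$\theta M_{n-j}/|\theta M_{n-j}|$.
\end{proof}

\begin{lemma}\label{escape}
There exist $\alpha>0$ and a neighborhood in which
\[
\mmp\big\{1+|g_{1,m}^{-1}(y)|\leq e^{\alpha m}(1+|y|)\big\}\leq Ce^{-\alpha m}
\quad\text{for all }y\in\mr^d,\ m\in\mn.
\]
\end{lemma}
\begin{proof}
The sequence $Y_m:=g_{1,m}^{-1}(y)=g_m^{-1}(Y_{m-1})$ is a Markov chain. It
extends to a Feller chain on the projective compactification of $\mr^d$. With
$V(y):=\log\sqrt{1+|y|^2}$, the increment $V(g^{-1}y)-V(y)$ extends to a
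continuous function of $g\in\mathcal{C}$ and of $y$ in the compactification. Let
$f(y)$ be its mean under $\mu$.

We claim that, under $\mu$, no stationary probability measure charges $\mr^d$.
Otherwise its normalized restriction to $\mr^d$ would be stationary. Draw $y,y'$
independently from this restriction. Then
$g_{1,m}^{-1}(y)-g_{1,m}^{-1}(y')=M_m^{-1}(y-y')$ is tight. By (F1) and
$-\lambda_d>0$, its norm tends to infinity a.s.\ on $\{y\neq y'\}$. Thus the
restriction is a point mass, located at a common fixed point. This contradicts
(H).

Every stationary probability measure is therefore carried by the hyperplane at
infinity, and by (F1) it gives $f$ the integral $-\lambda_d$. Limit points of
Ces\`aro averages of the laws of the chain, with arbitrary starting points, are
stationary. Consequently, $\inf_y\me(V(Y_{m_0})-V(y))>1$ for some $m_0$. This
inequality persists in a neighborhood. The increments of $V(Y_m)$ are bounded,
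so the Azuma--Hoeffding inequality completes the proof.
\end{proof}

For $F\in L^1(\mr)$ and $h>0$ put
\[
\cN_h(F):=\int(|F(y)|-h)^+\,\dd y.
\]
This is the $L^1$-distance from $F$ to the set of functions bounded by $h$. The
functional $\cN_h$ is convex, translation invariant and $1$-Lipschitz on $L^1$,
and it decreases with $h$. Also,
\begin{equation}\label{rules}
\cN_{h+h'}(F+F')\leq\cN_h(F)+\cN_{h'}(F'),\qquad
\cN_{\|\Psi\|_1h}(\Psi*F)\leq\|\Psi\|_1\,\cN_h(F).
\end{equation}

We come to the projection estimate. It says that, at high frequencies, the
different pieces of a measure which are projected onto the same short interval
do not add up. Put $K:=\lceil8/\gamma\rceil$ and fix a unit vector $\be$.

\begin{assertion}\label{proj}
Fix $\beta>0$ and a neighborhood provided by Lemma \ref{ld}. There is $c>0$ such
that the following holds in this neighborhood for all large $a\in\mn$, all
$N\geq Ka$ and all $\theta$. Let $L:=\theta M_N$ and $\Pi:=L/(L\be)$, with
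$\Pi:=0$ if $L\be=0$. Let $\sigma$ be a nonrandom signed measure on the ball
$B(0,e^a)\subset\mr^d$ of total variation at most $1$, and let
$\Delta:=\sup_z|\sigma|(B(z,e^{-a}))$. Then
\[
\me\,\cN_h(\psi_a*\Pi\sigma)\leq e^{-c\sqrt a},\qquad\text{where }\
h:=e^{(1+\beta)a}\Delta.
\]
\end{assertion}
\begin{proof}
{\sc Step 1: coordinates}. Reverse the numbering of the matrices, so that
$L=\theta A_N\cdots A_1$. Let $\cF_n$ be generated by $A_1,\ldots,A_n$, and put
\[
U_n:=A_n\cdots A_1,\qquad \be_n:=U_n\be/|U_n\be|,\qquad L_n:=\theta A_N\cdots A_{n+1}.
\]
Define $\cF_n$-measurable linear maps $\Pi_n:\mr^d\to\mr$ and
$D_n:\mr^d\to\be_n^\perp$ by
\[
U_nv/|U_n\be|=(\Pi_nv)\be_n+D_nv.
\]
If $L\be\neq0$, then
\begin{equation}\label{dec}
\Pi v=\Pi_nv+H_nD_nv,\qquad\text{where }\ H_n:=L_n/(L_n\be_n).
\end{equation}
For $n\leq n'$ and $W:=A_{n'}\cdots A_{n+1}$ we have
$|D_{n'}v|=|W\be_n\wedge WD_nv|/|W\be_n|^2$. In particular, with $C_1:=4C_0$,
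\begin{equation}\label{lower}
|D_nv|\leq e^{C_1(n'-n)}|D_{n'}v|.
\end{equation}
Let $\kappa>0$ be a small constant, to be chosen in Step 5, and put
\[
T:=e^{\kappa\sqrt a},\qquad G:=\lceil6\gamma^{-1}\log T\rceil,\qquad
n_1:=\lceil3a/\gamma\rceil.
\]
For large $a$ we have $n_1+G\leq N/2$. Let $\Omega$ be the event that
$L\be\neq0$ and
\begin{equation}\label{omega}
|H_n|\leq T,\qquad |D_{n'}v|\leq Te^{-\gamma(n'-n)}|D_nv|
\end{equation}
for all $v$ and all $0\leq n\leq n'\leq n_1+G$. By parts (a) and (c) of Lemma
\ref{ld}, for given $n,n'$ these bounds fail with conditional probability at
most $CT^{-c}$, given $\cF_n$. Hence $\mmp(\Omega^c)\leq Ca^2T^{-c}$. Since
$\cN_h(\psi_a*\Pi\sigma)\leq\|\psi_0\|_1$, we may discard $\Omega^c$.

Move the mass of $\sigma$ by at most $e^{-2a}$ to finitely many points, and round
the masses. Losing at most $e^{-a}$ in total variation, we obtain a finite sum of
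atoms of masses $\pm w$, with the same $w>0$ for all atoms. Several atoms may
have the same position. On $\Omega$ this changes $\psi_a*\Pi\sigma$ by at most
$CTe^{-a}$ in $L^1$. Now dilate the space by $e^a$. From here on the kernel is
$\psi_0$, the set of atoms has diameter at most $3e^{2a}$, and each unit ball
contains at most $C\Delta/w$ atoms. We shall split $\sigma=\sigma'+\sigma''$, in
a way depending on the matrices, so that
\begin{equation}\label{goal}
\me\big[\mathbf{1}_\Omega\|\psi_0*\Pi\sigma'\|_1\big]\leq C/T,\qquad
\|\psi_0*\Pi\sigma''\|_\infty\leq e^{\beta a}\Delta\quad\text{on }\Omega.
\end{equation}
Undoing the dilation then gives the proposition.

\smallskip
\noindent {\sc Step 2: one random phase}. There is $c_0\in(0,1)$, independent of
$\kappa$, such that for large $a$
\begin{equation}\label{phase}
\big|\me\big[e^{-\ii t\Pi_{n+G}v}\,\big|\,\cF_n\big]\big|\leq1-c_0
\end{equation}
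whenever $n<n_1$, $1\leq|t|\leq6$ and $1<|D_nv|\leq e^{C_1}$.

To see this, condition on $\cF_n$ and put $Y:=H_nD_nv$. If $|Y|>r$, then
$|L_n\be_n|\leq e^{C_1}|L_n|/r$. If $|Y-y|\leq\delta$ for some $y\in\mr$, then
$|L_n(D_nv-y\be_n)|\leq\delta|L_n|$, and the vector $D_nv-y\be_n$ has length at
least $1$. By Lemma \ref{ld}(c), we can choose first $r$ large and then $\delta$
small so that the following is true for large $a$. For every coset of $2\pi\mz$,
with probability at least $2/3$, the variable $tY$ is well defined and lies at
distance at least $\delta$ from this coset. By \eqref{dec},
\[
\Pi_{n+G}v=\Pi_nv+Y-H_{n+G}D_{n+G}v.
\]
The first term is $\cF_n$-measurable. The last one has modulus at most
$e^{C_1}T^2e^{-\gamma G}\leq CT^{-4}$ with conditional probability at least
$1-CT^{-c}$. So $t\Pi_{n+G}v$ lies at distance at least $\delta/2$ from any given
coset with conditional probability at least $1/2$. This proves \eqref{phase}.

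\smallskip
\noindent {\sc Step 3: merging}. Put $J:=\lceil16c_0^{-1}\log T\rceil$. We group
the atoms into {\it packets}. A packet $P$ of {\it rank} $j\in\{0,\ldots,J\}$
consists of $2^j$ atoms. It has a birth time and a {\it center} $x_P$, which is
the position of one of its atoms. Initially each atom is a packet of rank $0$,
born at time $-G$.

At the times $n=0,1,\ldots,n_1-1$ we proceed as follows. Call two existing
packets $P,P'$ {\it compatible} if they have the same rank $j<J$, both were born
no later than $n-G$, and $v:=x_{P'}-x_P$ satisfies
\[
|\Pi_nv|\leq T^2,\qquad 1<|D_nv|\leq e^{C_1}.
\]
By a fixed deterministic rule, choose a maximal family of disjoint compatible
ordered pairs. Replace each chosen pair $(P,P')$ by the packet $P\cup P'$, with
rank $j+1$, birth time $n$ and center $x_P$. We call $P$ its {\it first parent}.
All choices made at time $n$ are $\cF_n$-measurable.

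Let $\sigma'$ be the part of $\sigma$ which ends up in packets of rank $J$, and
let $\sigma'':=\sigma-\sigma'$.

\smallskip
\noindent {\sc Step 4: cancellation in $\sigma'$}. For a packet $Q$ of rank $j$
let $\sigma_Q$ be the corresponding part of $\sigma$, and put
\[
\Lambda_Q(t):=\frac1{2^jw}\int e^{-\ii t\Pi(x-x_Q)}\,\sigma_Q(\dd x),\qquad 1\leq|t|\leq6.
\]
If $Q$ is formed from $(P,P')$ at time $n$ and $v=x_{P'}-x_P$, then
$\Lambda_Q=\frac12(\Lambda_P+e^{-\ii t\Pi v}\Lambda_{P'})$. We define an adapted
version by $\Lambda^*_Q:=\Lambda_Q=\pm1$ in rank $0$ and
\[
\Lambda_Q^*:=\tfrac12\big(\Lambda_P^*+e^{-\ii t\Pi_{n+G}v}\Lambda_{P'}^*\big).
\]
By \eqref{dec} and \eqref{omega}, $|\Pi v-\Pi_{n+G}v|\leq CT^{-4}$ on $\Omega$.
Induction on the rank gives
\begin{equation}\label{approx}
|\Lambda_Q-\Lambda_Q^*|\leq CJT^{-4}\quad\text{on }\Omega.
\end{equation}
The value $\Lambda^*$ of a packet is known $G$ steps after its birth. Thus
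$\Lambda_P^*$ and $\Lambda_{P'}^*$ above are $\cF_n$-measurable, and
\eqref{phase} yields
\[
\me\big[|\Lambda_Q^*|^2\,\big|\,\cF_n\big]\leq\Big(1-\frac{c_0}2\Big)
\frac{|\Lambda_P^*|^2+|\Lambda_{P'}^*|^2}2 .
\]
Let $\mathcal{E}_j(t)$ be the sum of $2^jw|\Lambda_Q^*(t)|^2$ over all packets of
rank $j$ that are ever formed. Each packet is merged at most once, so
$\me\mathcal{E}_{j+1}(t)\leq(1-c_0/2)\me\mathcal{E}_j(t)$. Since
$\mathcal{E}_0\leq1$, we obtain
\begin{equation}\label{energy}
\me\mathcal{E}_J(t)\leq T^{-8}.
\end{equation}

On $\Omega$, each vector $v$ used in a merger satisfies $|\Pi v|\leq
T^2+e^{C_1}T\leq2T^2$. For a packet $Q$ of rank $J$, the measure $\Pi\sigma_Q$ is
therefore supported within distance $r_1:=2JT^2$ of $\Pi x_Q$. Within distance
$2r_1$ of this point we use the Cauchy--Schwarz inequality and Plancherel's
theorem, and elsewhere we use the decay of $\psi_0$. This gives
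\[
\|\psi_0*\Pi\sigma_Q\|_1\leq C\,2^Jw\bigg(r_1^{1/2}
\Big(\int_{1\leq|t|\leq6}|\Lambda_Q(t)|^2\dd t\Big)^{1/2}+\frac1{r_1}\bigg).
\]
The weights $2^Jw$ of these packets sum to at most $1$. Summing over $Q$, and
using Jensen's inequality, \eqref{approx} and \eqref{energy}, we get
\[
\me\big[\mathbf{1}_\Omega\|\psi_0*\Pi\sigma'\|_1\big]\leq
C\big(r_1^{1/2}JT^{-4}+r_1^{-1}\big)\leq C/T.
\]

\smallskip
\noindent {\sc Step 5: few atoms are left over}. We work on $\Omega$. For $j<J$
and $0\leq n\leq n_1$, a {\it $(j,n)$-cluster} is a family of packets of rank $j$
which exist just before time $n$, and whose centers have pairwise differences $v$
with $|\Pi v|\leq1$ and $|D_nv|\leq1$. Let $b_j$ be the largest size of a
$(j,n)$-cluster, over all $n$.

Take two members of a $(j,n)$-cluster with the same birth time $n'$, and let $v$
be the difference of their centers. We claim that
\begin{equation}\label{close}
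|D_{\min(n,\,n'+G)}v|\leq1.
\end{equation}
If not, there is a last time $l\in[n'+G,n)$ with $|D_lv|>1$. By \eqref{lower},
$|D_lv|\leq e^{C_1}$, and by \eqref{dec}, $|\Pi_lv|\leq1+e^{C_1}T\leq T^2$. The
two packets were thus compatible at time $l$, and neither of them was merged at
that time. This contradicts maximality and proves \eqref{close}.

For $j=0$, \eqref{close} says that $|D_0v|\leq1$. Then $|\Pi_0v|\leq1+T$ and
$|v|\leq T+2$. Hence $wb_0\leq CT^d\Delta$.

For $j\geq1$, \eqref{close} and \eqref{lower} give $|D_{n'}v|\leq e^{C_1G}$.
Consider all the members of the cluster that were born at time $n'$. Their first
parents existed just before time $n'$ and have the same centers as they do. These
parents can therefore be divided into at most $Ce^{dC_1G}$ families, each of
which is a $(j-1,n')$-cluster. There are at most $n_1$ values of $n'$, whence
\[
b_j\leq Cn_1e^{dC_1G}b_{j-1}.
\]

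Finally, by \eqref{omega}, $|D_{n_1}v|\leq3Te^{-a}\leq1$ for the difference $v$ of
any two atoms. So the packets of rank $j<J$ that remain at the end, and whose
centers are mapped by $\Pi$ into a given unit interval, form a
$(j,n_1)$-cluster. Every atom is mapped to within distance $r_1$ of the image of
the center of its packet. It follows that
\[
\|\psi_0*\Pi\sigma''\|_\infty\leq Cr_1\sum_{j<J}2^jwb_j\leq
Cr_1JT^d\big(Cn_1e^{dC_1G}\big)^J\Delta\leq e^{C\kappa^2a+o(a)}\Delta.
\]
The constant $C$ in the last exponent does not depend on $\kappa$. Choosing
$\kappa$ with $C\kappa^2<\beta$ completes the proof of \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
It suffices to consider large $s$. With $\alpha$ from Lemma \ref{escape}, put
\[
\beta:=\frac{\alpha}{8C_0},\qquad I:=\Big\lceil\frac3\beta\Big\rceil,\qquad
K_0:=4KI+1,\qquad N:=2Ks,\qquad m:=\Big\lfloor\frac s{2C_0}\Big\rfloor.
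\]
Let $\ve>0$ be sufficiently small in terms of $\alpha$, $\gamma$ and $C_0$. We
work in the intersection of the neighborhoods of Lemmas \ref{ld} and
\ref{escape}. We write $f\lessapprox g$ if $f\leq e^{C'\ve s}g$ for large $s$,
where $C'$ depends only on $K_0$. A quantity is {\it negligible} if it is at most
$Ce^{-c\sqrt s}$. All bounds below are uniform in $x$, $n$, $\theta$ and the law of
$(A,B)$.

Put $R:=e^{u(x)}$ and $n_0:=n-2NI$, so that $n_0\geq s$. For $0\leq i\leq I$ let
\[
\varrho_i:=\law\big(g_{1,\,n_0+2Ni}(x)/R\big).
\]
We have to show that $\|\psi_s*\theta\varrho_I\|_1$ is negligible. By Lemma
\ref{ld}(a) with $z=\ve s$, outside an event of negligible probability we have
$\|M_k\|\lessapprox1$ and $|Z_k|\lessapprox1$ for all $k\leq n$. Recall that
$g_{1,k}(x)=M_kx+Z_k$. In view of Lemma \ref{ld}(b), there is
$R_0$ with $1\leq R_0\lessapprox1$ such that, for all $i$ and $\theta$,
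\begin{equation}\label{size}
\varrho_i\big\{y:\ |y|>R_0\ \text{ or }\ R^{-1}+|\theta y|<R_0^{-1}\big\}
\quad\text{is negligible.}
\end{equation}

Put $h_i:=e^{(2-i\beta)s}$ and
$\mathcal{A}_i:=\{a\in\mz:|a-s|\leq(I-i)s/(2I)\}$. We prove by induction on $i$
that
\begin{equation}\label{ind}
\cN_{h_i}(\psi_a*\theta\varrho_i)\quad\text{is negligible for all $\theta$ and all }
a\in\mathcal{A}_i.
\end{equation}
This suffices. Indeed, $h_I\leq e^{-s}$, so \eqref{ind} for $i=I$ shows that the
integral of $|\psi_s*\theta\varrho_I|$ over $[-2R_0,2R_0]$ is negligible. The
integral over the complement is negligible by \eqref{size}.

For $i=0$, \eqref{ind} holds because $\|\psi_a\|_\infty\leq Ce^{3s/2}\leq h_0$.
Assume \eqref{ind} for some $i<I$, and fix $\theta$ and $a\in\mathcal{A}_{i+1}$.
Let $(g'_k)$ be an independent copy of $(g_k)$, and write $g'_{1,N}(y)=M'y+Z'$.
Let $Y$ have law $\varrho_i$ and be independent of both sequences. Put
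\[
\varrho':=\law(M'Y+Z'/R),\qquad L:=\theta M_N.
\]
The measure $\theta\varrho_{i+1}$ is the expectation of a translate of the random
measure $L\varrho'$. By convexity, it is enough to show that
$\me\,\cN_{h_{i+1}}(\psi_a*L\varrho')$ is negligible.

\smallskip
\noindent {\sc Step 1: replacing $\varrho'$ by a signed measure on random lines}.
Write $M'=s_1pq^{\sf T}+W$ as in the proof of Lemma \ref{ld}(b). By Lemma
\ref{ld}(a) there is an event $\mathcal{G}$, determined by $g'_1,\ldots,g'_N$ and
with complement of negligible probability, on which
\[
e^{-\ve N}\leq s_1\leq e^{\ve N},\qquad\|W\|\leq e^{-\gamma N},\qquad
|Z'|\lessapprox1,\qquad \sup_y\frac{|g'_{m+1,N}(y)|}{1+|y|}\lessapprox1.
\]
Define a random parametrized line by
\[
\ell(y):=g'_{1,N}(Ryq)/R=s_1yp+Z'/R,\qquad y\in\mr.
\]
Let $a_-$ and $a_+$ be the smallest and the largest elements of $\mathcal{A}_i$,
and put
\[
f:=(\vf_{a_+}-\vf_{a_-})*(q^{\sf T}\varrho_i).
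\]
By the induction hypothesis and \eqref{rules}, $\cN_{sh_i}(f)$ is negligible. Let
$f^\flat$ be obtained from $f$ by truncating its values at $\pm sh_i$ and setting
it equal to zero outside
\[
S:=\big\{y\in\mr:\ |y|\leq2R_0,\ \ R^{-1}+|y|\geq(2R_0)^{-1}\big\}.
\]
By \eqref{size} and $a_-\geq s/2$, the norm $\|f-f^\flat\|_1$ is negligible,
uniformly in $q$. Define the nonrandom signed measure
\[
\sigma:=\me\big[\mathbf{1}_{\mathcal{G}}\ \ell\big(f^\flat(y)\,\dd y\big)\big].
\]
Its total variation is at most $2\|\vf\|_1$, and it is supported in a ball
centered at $0$ of radius $\lessapprox1$. We claim that
\begin{equation}\label{repl}
\me\|\psi_a*L\varrho'-\psi_a*L\sigma\|_1\quad\text{is negligible.}
\end{equation}
Since $L$ is independent of $p$, Lemma \ref{ld} allows us to restrict attention to
the event where $\mathcal{G}$ occurs and $e^{-4\ve N}\leq|Lp|\leq|L|\leq e^{\ve
N}$. Condition on $(g_k)$ and $(g_k')$. If $|Y|\leq R_0$, the points $M'Y+Z'/R$
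and $\ell(q^{\sf T}Y)$ are at distance $|WY|\leq e^{-16s}R_0$. Replacing the first
point by the second therefore changes the convolution with $\psi_a$ by a
negligible amount in $L^1$. Next, $L\circ\ell$ is an affine map of $\mr$ whose
slope has modulus between $e^{-5\ve N}$ and $e^{2\ve N}$. The distance from $a$
to $a_\pm$ is at least $s/(2I)-1$. Hence, for small $\ve$, the Fourier transforms
of $q^{\sf T}\varrho_i$ and $f$ agree at all frequencies that matter, and
\[
\psi_a*(L\circ\ell)(q^{\sf T}\varrho_i)=\psi_a*(L\circ\ell)(f(y)\,\dd y).
\]
Replacing $f$ by $f^\flat$ and averaging proves \eqref{repl}.

\smallskip
\noindent {\sc Step 2: small balls have small mass}. We show that
\begin{equation}\label{ball}
|\sigma|(B(z,r))\lessapprox r\,h_i\,e^{-4\beta s}\quad\text{for all }z\in\mr^d
\text{ and }0<r\leq e^{-s/2}.
\end{equation}
On $\mathcal{G}$, a single line contributes at most $2rs_1^{-1}sh_i\lessapprox
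rh_i$. It contributes nothing unless $\ell(y)\in B(z,r)$ for some $y\in S$.
Suppose that there is such a $y$. Then $R\lessapprox1+R|y|\lessapprox
1+R|\ell(y)|$, and since $r\leq e^{-s/2}$, this implies
\[
R\lessapprox1+|Rz|.
\]
On the other hand, the inverse of $g'_{1,m}$ has Lipschitz constant at most
$e^{C_0m}\leq1/r$. Thus
\[
\big|(g'_{1,m})^{-1}(Rz)\big|\leq R+|g'_{m+1,N}(Ryq)|\lessapprox R.
\]
For small $\ve$, the last two displays force the event of Lemma \ref{escape} with
starting point $Rz$. This event has probability at most $Ce^{-\alpha m}\leq
Ce^{-4\beta s}$, and \eqref{ball} follows.

\smallskip
\noindent {\sc Step 3: projecting}. For each $a'\in\mathcal{A}_0$ we have
$s/2\leq a'\leq3s/2$ and $N\geq Ka'$. Apply Proposition \ref{proj} to
$\sigma/(2\|\vf\|_1)$. By \eqref{ball}, there is $h'\lessapprox h_ie^{-2\beta s}$
such that $\me\,\cN_{h'}(\psi_{a'}*\Pi\sigma)$ is negligible for all
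$a'\in\mathcal{A}_0$.

Outside an event of negligible probability, $e^{-4\ve N}\leq|L\be|\leq e^{\ve N}$.
Since $L=(L\be)\Pi$, the function $\psi_a*L\sigma$ is then an $L^1$-normalized
dilate of $\Psi*\Pi\sigma$, where $\Psi$ is an $L^1$-normalized dilate of $\psi_a$.
For small $\ve$, comparison of Fourier transforms gives
$\Psi=\Psi*\sum_{a'\in\mathcal{A}_0}\psi_{a'}$. By \eqref{rules},
\[
\cN_{h''}(\psi_a*L\sigma)\leq C\sum_{a'\in\mathcal{A}_0}\cN_{h'}(\psi_{a'}*\Pi\sigma),
\qquad\text{where }\ h'':=Cse^{4\ve N}h'.
\]
We have $h''\lessapprox h_ie^{-2\beta s}$, so $h''\leq h_{i+1}$ for small $\ve$.
Together with \eqref{repl}, this completes the induction.
\end{proof}

We record a special case of Theorem \ref{key}. If $|x|\leq e^{s-1}$, then
$u(x)\leq s$, and the theorem applies with $s+u(x)$ in place of $s$ and
$n=2K_0s$. Thus
\begin{equation}\label{special}
\sup_\theta\big\|\psi_s*\law(\theta g_{1,2K_0s}(x))\big\|_1\leq Ce^{-c\sqrt s},
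\qquad s\in\mn,\ |x|\leq e^{s-1}.
\end{equation}

In the rest of this section $(A,B)$ has law $\mu$, so Lemma \ref{ld} holds for
every small $\ve$. Since $g_{1,n}(x)=M_nx+Z_n$, it follows that for all
$\delta,D>0$
\begin{equation}\label{far}
\sup_\theta\mmp\{|\theta g_{1,n}(x)|\leq D\}\leq Ce^{-cn}\quad\text{whenever }
|x|\geq e^{\delta n},
\end{equation}
where $c$ depends only on $\delta$ and $\mu$. To integrate \eqref{special} against
an infinite measure we need the following lemma.

\begin{lemma}\label{growth}
Let $\nu$ be a nonzero invariant Radon measure, and put $v(t):=\nu(B(0,e^t))$.

\noindent (a) $\log v(t)=o(\sqrt t)$ as $t\to\infty$.

\noindent (b) For each $D>0$ and all $t\geq0$,
$\sup_\theta\nu\{y:|\theta y|\leq D,\ |y|\geq e^t\}\leq C_De^{-ct}$.
\end{lemma}
\begin{proof}
(a) Fix $\delta>0$ and put $n:=\lceil t/\delta\rceil$. As $t\to\infty$, we have
$\mmp\{|Z_n|<e^t/2\}\to1$ by Lemma \ref{ld}(a). By (F3),
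$\mmp\{\|M_n\|\leq e^{-\sqrt n}/2\}$ tends to some $p_0>0$ which does not depend on
$\delta$. When both events occur, $g_{1,n}$ maps $B(0,e^{t+\sqrt n})$ into
$B(0,e^t)$. By invariance,
\[
v\big(t+\sqrt{t/\delta}\big)\leq(2/p_0)\,v(t)\quad\text{for large }t.
\]
For large $t$, the step from $t$ to $t+\sqrt{t/\delta}$ increases $\sqrt t$ by at
least $1/(3\sqrt\delta)$. Hence $\limsup_{t\to\infty}t^{-1/2}\log
v(t)\leq3\sqrt\delta\log(2/p_0)$, and we let $\delta\to0$.

(b) Each map $g_k$ changes $\log(1+|x|)$ by a bounded amount. Take
$n:=\lfloor\delta t\rfloor$ with $\delta>0$ small. Then, for large $t$, the
inequalities $e^t\leq|g_{1,n}(x)|<e^{t+1}$ imply $e^{t/2}\leq|x|<e^{2t}$. By
invariance and \eqref{far},
\[
\nu\{y:|\theta y|\leq D,\ e^t\leq|y|<e^{t+1}\}\leq Ce^{-ct}v(2t).
\]
Use (a) and sum over $t,t+1,\ldots$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{growth}(b) shows that $\theta\nu$ is Radon. Let $\chi$ be a smooth
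function supported in $[-D,D]$, and let $F$ be the finite measure
$\chi\cdot\theta\nu$. For $s\in\mn$ put
\[
\nu_s:=\int_{|x|\leq e^{s-1}}\law(g_{1,2K_0s}(x))\,\nu(\dd x).
\]
By invariance, $\nu-\nu_s$ is the same integral over $\{|x|>e^{s-1}\}$. Only points
with $|x|<e^{Cs}$ can be mapped into $B(0,e^s)$ in $2K_0s$ steps. Therefore, by
\eqref{far} and Lemma \ref{growth},
\[
(\nu-\nu_s)\{y:|\theta y|\leq D\}\leq C_De^{-cs}\big(1+v(Cs)\big).
\]
Since $\chi$ is Lipschitz,
\[
\big\|\psi_s*(\chi\cdot\theta\nu_s)-\chi\cdot(\psi_s*\theta\nu_s)\big\|_1\leq
C_\chi e^{-s}v(s).
\]
Finally, $\|\psi_s*\theta\nu_s\|_1\leq Ce^{-c\sqrt s}v(s)$ by \eqref{special}.
These three bounds and Lemma \ref{growth}(a) give
\[
\|\psi_s*F\|_1\leq C_\chi e^{-c\sqrt s},\qquad s\in\mn,
\]
uniformly in $\theta$, with $c$ independent of $\chi$. So $(\vf_s*F)_{s\in\mn}$ is a
Cauchy sequence in $L^1$. It converges weakly to $F$, and hence $F$ is absolutely
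continuous. Moreover, $\|F-\vf_s*F\|_1\leq C_\chi e^{-c\sqrt s}$, so that
\[
\|F(\cdot+h)-F\|_1\leq C_\chi\big(he^s+e^{-c\sqrt s}\big).
\]
Take $s:=\lceil\frac12\log(1/h)\rceil$. Since $\chi$ is arbitrary, the theorem
follows.
\end{proof}

\section{Proofs of Proposition \ref{sing}, Theorems \ref{main2} and \ref{main3}
and Corollary \ref{bern}}

\begin{proof}[Proof of Proposition \ref{sing}]
Choose $\delta\in(0,\gamma/10)$ with $\log k+\lambda_2+3\delta<0$. Let $E_n$ be the
union of the ellipsoids $g_{1,n}(B(0,e^{\delta n}))$ over those values of
$g_{1,n}$ for which $\|{\wedge^2}M_n\|\leq e^{(\lambda_2+\delta)n}$. The image of
$E_n$ under a linear map $\mr^d\to\mr^2$ has area at most
$Ck^ne^{(\lambda_2+3\delta)n}$, which tends to zero. On the other hand, invariance,
\eqref{far} and Lemma \ref{ld}(a) yield
\[
\nu(B(0,D)\setminus E_n)\leq C_De^{-cn}v(Cn)
\]
for large $n$. By Lemma \ref{growth}(a) the right-hand side is summable. Thus $\nu$
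is carried by $\liminf_nE_n$, and this set has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $X_0:=0$ and $X_j:=g_j(X_{j-1})$, so that $X_n$ has the same law as $Z_n$. For
an integer $a\leq n/(3K_0)$ define the stopping time
\[
\tau:=n\wedge\inf\big\{j\geq0:\ n-j\leq2K_0(a+u(X_j))\big\}.
\]
Note that $\tau>0$ and that $u(X_j)$ has bounded increments. On $\{\tau<n\}$ the
integer $s:=a+u(X_\tau)$ therefore satisfies $2K_0s-C\leq n-\tau\leq2K_0s$. If
$n-\tau$ exceeds a suitable constant, Theorem \ref{key} applies to the last
$n-\tau$ steps, started at $X_\tau$. Consequently,
\begin{equation}\label{stop}
\omega_n(a):=\sup_\theta\|\psi_a*\law(\theta Z_n)\|_1\leq C\,\me e^{-c\sqrt{n-\tau}}.
\end{equation}
If $a\geq0$, then $n-\tau\geq2K_0a$. Hence
\begin{equation}\label{dom}
\omega_n(a)\leq Ce^{-c\sqrt a},\qquad 0\leq a\leq n/(3K_0).
\end{equation}

We next check that $|Z_n|\to\infty$ in probability. Let $\zeta\geq0$ be a Schwartz
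function with $\zeta\geq1$ on $[-1,1]$ whose Fourier transform is supported in
$[-1,1]$. For $t\in\mn$, $y\in\mr$ and $n\geq6K_0t$, \eqref{dom} gives
\begin{align*}
\mmp\{|\theta Z_n-y|\leq e^{-2t}\}&\leq\int\zeta(e^{2t}(z-y))\,
\big(\vf_{2t}*\law(\theta Z_n)\big)(z)\,\dd z\\
&\leq Ce^{-2t}\|\vf_t\|_\infty+C\sum_{t\leq a<2t}\omega_n(a)\leq Ce^{-c\sqrt t}.
\end{align*}
By (F3) and Kolmogorov's zero-one law, $\sup_j\|M_j\|=\infty$ a.s. Given $D>0$,
condition on the first time $j$ at which $\|M_j\|\geq De^{2t}$ and on
$g_1,\ldots,g_j$. We have $Z_n=Z_j+M_jg_{j+1,n}(0)$. So the event $\{|Z_n|\leq D\}$
confines a one-dimensional marginal of $g_{j+1,n}(0)$ to a given interval of length
$2e^{-2t}$. It follows that $\limsup_n\mmp\{|Z_n|\leq D\}\leq Ce^{-c\sqrt t}$ for
every $t$, as claimed.

For fixed $a\in\mz$ and $j\in\mn$ we now have
\[
\mmp\{n-\tau<j\}\leq\mmp\{2K_0(a+u(X_{n-j}))<j\}\to0,\qquad n\to\infty.
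\]
By \eqref{stop}, $\omega_n(a)\to0$ for each fixed $a\in\mz$.

Put $c_*:=1/(6K_0)$ and $a_n:=\lfloor2c_*n\rfloor$. Let $\Gamma_n$ be the difference
of the densities of $e^{-c_*n}U$ and $bU$. For a fixed negative integer $a_0$,
\[
\|\Gamma_n*\law(\theta Z_n)\|_1\leq\|\Gamma_n*\vf_{a_0}\|_1
+2\sum_{a_0\leq a<a_n}\omega_n(a)+\|\Gamma_n-\Gamma_n*\vf_{a_n}\|_1 .
\]
The first term is at most $C(1+b)e^{a_0}$. The sum tends to zero by \eqref{dom} and
dominated convergence. The last term is $O(e^{c_*n-a_n})$. Letting $n\to\infty$ and
then $a_0\to-\infty$ proves the first assertion. The second one follows because, as
$b\to\infty$, the fractional part of $y+bU$ tends to the uniform law in total
variation, uniformly in $y\in\mr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Take the neighborhood of Theorem \ref{key}, and a law in it whose top exponent is
negative. Then $\me\log\|M_j\|<0$ for some $j$, and so $\me\|M_j\|^r<1$ for some
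$r\in(0,1)$. This implies $\me|Z|^r<\infty$. We have $Z=g_{1,2K_0s}(Z')$, where $Z'$
is a copy of $Z$ independent of $g_{1,2K_0s}$. By \eqref{special},
\[
\|\psi_s*\law(\theta Z)\|_1\leq Ce^{-c\sqrt s}+C\,\mmp\{|Z|>e^{s-1}\}.
\]
The right-hand side is summable in $s$. Hence $\vf_s*\law(\theta Z)$ converges in
$L^1$, and $\theta Z$ has a density.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bern}]
The series equals $\theta Z$, where $Z$ is the perpetuity generated by the pair
$(\rho A,\pm v)$. This pair has top exponent $\lambda_1+\log\rho$. For
$\rho=e^{-\lambda_1}$ it satisfies (H), since the independent sign rules out a common
fixed point. Its law depends continuously on $\rho$, and the supports stay in a
compact set for $\rho$ near $e^{-\lambda_1}$. It remains to apply Theorem
\ref{main3}.
\end{proof}

\end{document}
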